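\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}
\def\R{\mathbb R}\def\Z{\mathbb Z}\def\B{\mathbb B}\def\Sp{\mathbb S}
\def\N{\mathcal N}\def\M{\mathcal M}\def\cH{\mathcal H}\def\cK{\mathcal K}
\def\cW{\mathcal W}\def\cE{\mathcal E}\def\cT{\mathcal T}\def\cY{\mathcal Y}
\def\<{\langle}\def\>{\rangle}\def\eps{\varepsilon}\def\k{\mathbf k}
\DeclareMathOperator{\avg}{avg}

\title[The exact $L^p$ range of wave operators]{The exact $L^p$ range of wave operators for higher order Schr\"odinger operators with arbitrary zero singularities}
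\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
Let $H=(-\Delta)^m+V$ on $\R^n$, where $m\ge2$, $n\ge1$, and $V$ is real and decays polynomially (with a standard smoothness condition in high dimensions). We give necessary and sufficient conditions for the wave operators to be bounded on $L^p$, for every $1\le p\le\infty$. No spectral assumption is made: zero may be a resonance of any kind or an eigenvalue, and positive eigenvalues are allowed.

The wave operators are always of weak type $(1,1)$. For $2<p<\infty$ they are bounded on $L^p$ if and only if every solution of $H\phi=0$ in $L^{p,\infty}$ belongs to $L^{p'}$. If $n>2m$, they are bounded on $L^\infty$ if and only if every decaying solution is integrable. The remaining endpoints are decided by the scattering data at zero energy. In particular, both endpoints fail whenever $n<2m$ is odd and zero is regular.
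\end{abstract}
\maketitle
\tableofcontents

\section{Introduction}
\subsection{Backgrounds}
Let $m\ge2$, $H_0=(-\Delta)^m$ and $H=H_0+V$ on $\R^n$, where $V$ is real and $|V(x)|\lesssim\<x\>^{-\beta}$. For $\beta>1$ the wave operators
\[
W_\pm=\text{s-}\lim_{t\to\pm\infty}e^{itH}e^{-itH_0}
\]
exist and are complete \cite{Agmon,Kuroda}. They satisfy
\begin{equation}\label{inter}
W_\pm^*W_\pm=I,\qquad f(H)P_{ac}(H)=W_\pm f(H_0)W_\pm^*,
\end{equation}
so their $L^p$ bounds carry estimates from $H_0$ to $H$.

Cheng, Soffer, Wu and Yao \cite{CSWY1} studied these bounds for odd $n\le4m-1$, assuming that $H$ has no positive eigenvalue. They sort the zero energy into types $0\le\k\le m_n+1$, the last being an eigenvalue, and prove boundedness on an interval $1<p<p_\k$. When $p_\k<\infty$ they prove unboundedness for $p>p_\k$; in the eigenvalue case this requires a particular resonance to be present as well. Their sequel \cite{CSWY2} treats even $n\le4m$ in the same way. For $n>2m$ and an eigenvalue without resonances, Erdo\u{g}an, Green and LaMaster \cite{EGL1,EGL2} gave sufficient moment conditions for larger ranges of $p$.

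For general $m$, these works leave four questions: the true range when zero is an eigenvalue, the critical exponent itself, the endpoints $p=1,\infty$, and the effect of positive eigenvalues. We answer all four, in every dimension.

\subsection{The main results}
For $b\in\R$ put
\[
\N_b=\{\phi:\ H\phi=0,\ \<x\>^b\phi\in L^\infty\},\qquad
\N=\{\phi\in\N_0:\ \phi(x)\to0\text{ as }|x|\to\infty\}.
\]
\begin{definition}
A solution $\phi\in\N$ has \emph{order} $d\in\{1,\dots,n\}$ if $\phi=h+O(|x|^{-d-1/2})$ at infinity, with $h\ne0$ homogeneous of degree $-d$. We set
\[
a_H=\max\big\{\min(d,n-d):\ d\text{ is the order of some }\phi\in\N\big\},
\]
and $a_H=0$ if no order occurs.
\end{definition}
By Lemma \ref{asym}, an element of $\N$ without an order is $O(|x|^{-n-1/2})$. Orders $d\le n/2$ belong to resonances and orders $d>n/2$ to eigenfunctions.

\begin{assumption}\label{A}
(i) $\beta>\max\{2m+2w,\,n+4\}$. Here either $w=m$, or $1\le w<m$ is such that $b_0:=w-m+\frac n2\in\Z+\frac12$ and $\N_{b_0}=\{0\}$.

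(ii) If $n\ge4m$, then $\mathcal F\big(\<x\>^{\frac{2n-4m}{n-1-\delta}+\delta}V\big)\in L^{\frac{n-1-\delta}{n-2m-\delta}}$ for some small $\delta>0$.
\end{assumption}
The choice $w=m$ is always allowed. Thus for $n\le4m-1$ the bound $\beta>\max\{4m,n+4\}$ is all that is needed.

\begin{theorem}\label{main}
Let Assumption \ref{A} hold and $1<p<\infty$. Then
\[
W_\pm\in\B(L^p(\R^n))\quad\Longleftrightarrow\quad p\le2\ \text{ or }\ p<n/a_H .
\]
For $p>2$ the condition is equivalent to $\N\cap L^{p,\infty}\subset L^{p'}$.
\end{theorem}

Let $S(\lambda)$ be the scattering matrix at energy $\lambda^{2m}$, and let $\varphi(x,\xi)$ be the distorted plane waves associated with $W_-$. We shall see that $S(0)=\lim_{\lambda\to0}S(\lambda)$ exists. Consider the condition
\begin{equation}\tag{D}\label{D}
\int_0^1\|S(\lambda)-I\|\,\frac{d\lambda}\lambda<\infty .
\end{equation}

\begin{theorem}\label{end}
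Let Assumption \ref{A} hold. If $n=4m-1$, assume also that $\<x\>^{1+\delta}V\in H^\delta$ for some $\delta>0$.

\emph{(i)} $W_\pm$ are of weak type $(1,1)$.

\emph{(ii)} $W_\pm\in\B(L^1)$ if and only if \eqref{D} holds and $W_\pm f\in L^1$ for some $f\in C_c^\infty$ with $\int f\neq0$.

\emph{(iii)} Let $n>2m$. Then $W_\pm\in\B(L^\infty)$ if and only if $\N\subset L^1$.

\emph{(iv)} Let $n\le2m$ and $\beta>n+4w$. Then $W_\pm\in\B(L^\infty)$ if and only if \eqref{D} holds and $W_\pm^*\eta\in L^1$ for all $\eta\in C_c^\infty$.
\end{theorem}

In odd dimensions these criteria take an explicit form. By Proposition \ref{red}, the limit
\[
t(\xi,\omega)=\lim_{\lambda\to0}\lambda^{n-2m}\,\mathcal F\big(V\varphi(\cdot,\lambda\omega)\big)(\lambda\xi),\qquad|\xi|\le2,\ |\omega|=1,
\]
exists and is a polynomial in $\xi$ of degree less than $2m$. Let $\bar t_l$ be the homogeneous part of degree $l$ of $\int_{\Sp^{n-1}}t(\cdot,\omega)\,d\omega$.

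\begin{theorem}\label{odd}
Let $n$ be odd, under the hypotheses of Theorem \ref{end}.

\emph{(i)} $W_\pm\in\B(L^1)$ if and only if $S(0)=I$, $\bar t_0=0$, and $\sum_{l\ge1}\cot\big(\frac{\pi l}{2m}\big)\bar t_l$ is constant on $\Sp^{n-1}$.

\emph{(ii)} Let $n<2m$ and $\beta>n+4w$. Then $W_\pm\in\B(L^\infty)$ if and only if $S(0)=I$ and $\varphi(\cdot,\xi)$ converges in $\mathcal D'$ as $\xi\to0$.
\end{theorem}

\begin{corollary}\label{reg}
Let Assumption \ref{A} hold, let $n<2m$, and let $\ell$ be the largest integer less than $m-\frac n2$. If $\N_{-\ell-1/2}=\{0\}$, then $S(0)\ne I$, and $W_\pm$ are unbounded on $L^1$ and on $L^\infty$.
\end{corollary}

\begin{remark}
Let $n\le4m-1$ be odd, and let zero have type $\k$ in the sense of \cite{CSWY1}.
\begin{itemize}
\item That paper assumes $\beta>4m-n+4\k+4$ if $n<2m$, and $\beta>n+4\k+5$ if $n>2m$. We may take $w=\min\{m,\ \k+1+\max(0,\frac{n-1}2-m)\}$, so its hypotheses imply those of Theorems \ref{main}--\ref{odd}. Theorem \ref{main} needs neither the absence of positive eigenvalues nor smoothness at $n=4m-1$.
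\item Without a zero eigenvalue, $n/a_H$ is the exponent $p_\k$ of \cite{CSWY1}, and a finite $p_\k$ is now shown to be excluded. With a zero eigenvalue, $n/a_H$ replaces $\frac{2n}{n-1}$. It is strictly larger unless an order $\frac{n\pm1}2$ occurs or $n=1$.
\item Under the decay assumed there, Lemma \ref{asym} shows that the hypothesis of Corollary \ref{reg} is exactly $\k=0$. The endpoint failure expected in \cite{CSWY1} therefore occurs for every regular potential.
\end{itemize}
\end{remark}

\begin{remark}
We keep the smoothness conditions of \cite{EG22} for $n\ge4m$, and for the endpoint statements when $n=4m-1$. We do not know whether the latter is needed. For $n\ge4m$ some smoothness is necessary \cite{EGG}. We make no claim that the decay rates are optimal.
\end{remark}

\subsubsection{An application}
By \eqref{inter}, Theorem \ref{main} and the free dispersive estimate,
\[
\|e^{itH}P_{ac}(H)\|_{L^{p'}\to L^p}\lesssim|t|^{-\frac nm(\frac12-\frac1p)},\qquad2\le p<n/a_H .
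\]

\subsection{Further related backgrounds}
For $m=1$ the theory began with Yajima \cite{Y95}. Threshold eigenvalues and moment conditions were studied in \cite{GG16,Y16}, and the endpoints have recently been classified by Huang and Yao \cite{HY} and by Cheng, Miao and Yao \cite{CMY1,CMY2}. For $m=2$, dimensions $1$, $3$ and $4$ are treated in \cite{GG21,MWY1,MWY2,MWY3,GY}. These papers contain special cases of our results, including endpoint counterexamples and weak $(1,1)$ bounds for $n=1,3$. The regular case with $n>2m$ is due to Erdo\u{g}an and Green \cite{EG22,EG23}, in part under slightly less decay than ours. They note in \cite{EG22} that the effect of positive eigenvalues was unknown.

The proof of Lemma \ref{asym} shows that, for $n>2m$, a solution $\phi\in\N$ is integrable exactly when $\widehat{V\phi}(\xi)=c|\xi|^{2m}+o(|\xi|^{2m})$ at the origin for some constant $c$. So Theorem \ref{end}(iii) is the higher order form of the harmonic second moment condition of \cite{CMY2}. It sharpens the sufficient condition of \cite{EGL2}, which also asks that $c=0$.

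\subsection{The outline of the proof}
We do not classify resonances. Instead we bound the operator $T=(I+VR_0)^{-1}V$ at imaginary energies by self-adjointness, in a norm that weights each moment by a power of the frequency. Up to a small error, $T$ is a quotient of series in powers and logarithms. Such a quotient has the same size on every ray, so the bound passes to real energies. Weighted moment projections come from \cite{CHHZ}, the use of self-adjointness to limit threshold singularities from \cite{JN}, and a Fredholm theory for such series from \cite{MS}.

This reduces the low energy part, at distances beyond the wavelength, to an explicit model. As in \cite{GG21,MWY3,CSWY1}, its main term is a singular integral in the radial variable. At shorter distances we use weighted elliptic estimates for $H$ at zero energy, and this is where $a_H$ enters. Positive eigenvalues are removed by a finite rank perturbation that does not change $W_\pm$.

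\subsection{Notations and organization}
We write $\hat f(\xi)=\int e^{-ix\xi}f$, $D=-i\nabla$, $e_\xi=e^{ix\xi}$, $\hat x=x/|x|$ and $\Sp=\Sp^{n-1}$. The inner product is linear in the first variable, and $\avg_Q$ is the mean over $Q$. The notation $F=O_l(\lambda^s)$ means that $\|(\lambda\partial_\lambda)^kF\|\lesssim\lambda^s$ for $k\le l$. For functions of $x$, replace $\lambda\partial_\lambda$ by $x\cdot\nabla$. Boundedness on $L^p$ refers to functions in $L^2\cap L^p$. A kernel is \emph{admissible} if it satisfies Schur's test on $L^1$ and $L^\infty$. Since $W_+f=\overline{W_-\bar f}$, we treat only $W=W_-$.

Fix a smooth nonincreasing $\chi$, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Put $\chi_j=\chi(2^j|D|)$, $\psi_j=\chi_j-\chi_{j+1}$ and $\chi_*=\chi(|D|/8)$. The letter $\psi$ denotes any smooth function supported in $[\frac12,2]$, and $\psi^{[k]}(\tau)=\tau^{2mk}\psi(\tau)$.

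Section \ref{s2} collects the tools. Sections \ref{s3} and \ref{s4} treat low and high energies, and Section \ref{s5} proves the main results. The two key lemmas are proved in Section \ref{s6} and the expansions in Appendix \ref{app}. Assumption \ref{A} holds throughout.

\section{Preliminaries}\label{s2}
\subsection{The free resolvent}
Put $\sigma=\beta/2$, $X=L^2_\sigma$, $X^*=L^2_{-\sigma}$ and $L=\lfloor\frac{n+3}2\rfloor$. Then $V\in\B(X^*,X)$, $X\subset L^1$ and $\frac{n+1}2<L<\sigma-\frac12$. Let $R_0(\zeta)=(H_0-\zeta^{2m})^{-1}$ for $0<\arg\zeta\le\frac\pi{2m}$, and let $R_0(\lambda)$ be its boundary value for $\lambda>0$. Set $T(\zeta)=(I+VR_0(\zeta))^{-1}V$ where the inverse exists on $X$. We use the following standard facts \cite{Agmon,Kuroda,Yafaev,FSWY}.

(F1) $R_0(\zeta):X\to X^*$ is compact. The function $R_0(\lambda)$ is $C^L$ on $(0,\infty)$, and its derivatives of order $0,\dots,L$ are $O(\lambda^{1-2m})$ as $\lambda\to\infty$.

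(F2) If $g\in L^2_s$ with $s>\frac12$, and $\hat g$ vanishes on $|\xi|=\lambda$, then $R_0(\lambda)g\in L^2_{s-1}$. The nonzero eigenvalues of $H$ have finite multiplicity and no nonzero finite accumulation point. There is no singular continuous spectrum.

(F3) Let $E$ be the spectral measure of $|D|$. If $T(\lambda)$ exists on the support of $\theta\in C_c^\infty(0,\infty)$, then
\begin{equation}\label{stat}
(W-I)\theta(|D|)=-\int R_0(\lambda)T(\lambda)\theta(\lambda)\,dE(\lambda).
\end{equation}
This remains true if we add to $V$ a self-adjoint finite rank operator with range in $X$. We have $\varphi(\cdot,\xi)=e_\xi-R_0(|\xi|)T(|\xi|)e_\xi$ and $V\varphi=Te_\xi$. The kernel of $S(\lambda)-I$ is a nonzero constant times $\lambda^{n-2m}\<T(\lambda)e_{\lambda\omega},e_{\lambda\omega'}\>$.

The kernel of $R_0(\lambda)$ is $\lambda^{n-2m}G(\lambda x)$, with $G$ radial. Let $\Omega_\alpha(y)=\int_\Sp\omega^\alpha e^{-iy\omega}d\omega$. The Bessel function asymptotics give, for $|\alpha|\le2m-\frac n2$,
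\begin{align}
D^\alpha G(x)&=O_\infty(|x|^{-n/2}),&&|x|\lesssim1,\label{G0}\\
D^\alpha G(x)&=e^{i|x|}|x|^{-\frac{n-1}2}\big(c_1\hat x^\alpha+O_\infty(|x|^{-1})\big),&&|x|\gtrsim1,\label{G1}
\end{align}
with $c_1\ne0$. Moreover $\Omega_\alpha=\sum_\pm e^{\pm i|y|}\Omega_\alpha^\pm$ with $\Omega_\alpha^\pm=O_\infty(1)$, and
\begin{equation}\label{Om}
\Omega_\alpha^-(y)=|y|^{-\frac{n-1}2}\big(c_2\hat y^\alpha+O_\infty(|y|^{-1})\big),\qquad|y|\gtrsim1,\quad c_2\neq0 .
\end{equation}

\subsection{Zero energy solutions}
The three lemmas of this subsection belong to standard elliptic theory (compare \cite{LM}). We include short proofs.

\begin{lemma}\label{ell}
Let $u_0,\dots,u_{n+1}$ be integrable, possibly vector valued, functions on $Q=B(x_0,2r)$. Suppose that $r^{2m}|H_0u_k|\le C(|u_k|+|u_{k+1}|)+F$ for $k\le n$, where $F$ is a constant. Then on $B(x_0,r)$,
\[
r^{|\alpha|}|\partial^\alpha u_0|\lesssim F+\sum_k\avg_Q|u_k|,\qquad|\alpha|<2m .
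\]
\end{lemma}
\begin{proof}
Scale to $r=1$. If $\frac1q-\frac1{q_1}\le\frac1n$, then $\|u\|_{L^1}+\|H_0u\|_{L^q}$ controls $\|u\|_{L^{q_1}}$ on a smaller ball. After $n$ steps $u_0$ and $u_1$ are bounded, hence so is $H_0u_0$.
\end{proof}

A sequence $(u_k)_{k\in\Z}$ is a \emph{chain at scale} $R\ge1$ if $Hu_k=R^{-2m}u_{k+1}$. Since $\beta>2m$, Lemma \ref{ell} applies to a chain with $r=\frac18\min(\<x_0\>,R)$. Our examples are $u_k=W\psi^{[k]}(R|D|)f$, and $u_k=\varphi(\cdot,\xi)$ with $R=1/|\xi|$.

For $q\in\{2,\infty\}$ put $\|v\|_{b,q}=\sup_x\<x\>^b\big(\avg_{B(x,\<x\>/4)}|v|^q\big)^{1/q}$, with the usual meaning for $q=\infty$.

\begin{lemma}\label{fred}
Let $b\notin\Z$. Then $\dim\N_b<\infty$. Suppose that $\eta_1,\dots,\eta_r$ are $O(\<x\>^{-d})$ with $d>n-b$, and that no nonzero element of $\N_b$ is orthogonal to all of them. Then
\[
\|v\|_{b,q}\lesssim\|Hv\|_{b+2m,q}+\sum_l|\<v,\eta_l\>|
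\]
whenever the left side is finite.
\end{lemma}
\begin{proof}
Suppose that $\|v_k\|_{b,q}=1$ and $\|Hv_k\|_{b+2m,q}\to0$, and let half the supremum be attained at $x_k$. If $|x_k|\to\infty$ along a subsequence, interior estimates show that $|x_k|^bv_k(|x_k|\,\cdot)$ has a nonzero limit point $v$. It satisfies $H_0v=0$ and $|v|\lesssim|x|^{-b}$ on $\R^n\setminus0$. Each spherical harmonic coefficient of $v$ is a combination of $r^e$ and $r^e\log r$ with $e\in\Z$. As $b\notin\Z$, this forces $v=0$, a contradiction.

So $x_k$ is bounded, and a subsequence of $v_k$ converges locally to a nonzero element of $\N_b$. By dominated convergence, the $\<v_k,\eta_l\>$ cannot all tend to zero. This proves the estimate. If $\N_b$ were infinite dimensional, we could choose normalized $v_k\in\N_b$ tending to $0$ in $\mathcal D'$, which is also impossible.
\end{proof}

\begin{lemma}\label{asym}
Let $b\notin\Z$, $b>2m-\beta$, $d=\lceil b\rceil$ and $\phi\in\N_b$. Then at infinity
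\[
\phi=h+q\log|x|+O(|x|^{-d-1/2}),
\]
where $h$ and $q$ are homogeneous of degree $-d$ and $q$ is a polynomial. We have $q=0$ unless $n$ is even and $n\le2m$. If $n>2m$ and $d=0$, then $h$ is constant.
\end{lemma}
\begin{proof}
Let $\Phi$ be the fundamental solution of $H_0$. It is $c|x|^{2m-n}$, times $\log|x|$ if $n\le2m$ is even. The function $F=V\phi$ is $O(\<x\>^{-\beta-b})$, and $\beta+b>\max\{2m,2m+d+1\}$ because $\beta>2m+2$. The sum $\phi+\Phi*F$ is tempered and polyharmonic, hence a polynomial. Taylor expansion of $\Phi(x-y)$ in the region $|y|<|x|/2$ gives
\[
\Phi*F=\sum_{|\alpha|\le2m-n+d}\frac{\partial^\alpha\hat F(0)}{\alpha!}D^\alpha\Phi+O(|x|^{-d-1}\log|x|).
\]
The terms of degree greater than $-d$ must cancel, since $\phi=O(|x|^{-b})$.
\end{proof}

\subsection{The asymptotic expansion of $T(\lambda)$}
Fix an irrational $\eps\in(0,\frac14)$ with $m+w+\eps<\sigma$, and put
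\[
\nu=w+m-\tfrac n2+\eps,\qquad K=\lfloor\nu\rfloor\le2m-\tfrac n2 .
\]
Below, $\alpha$ and $\alpha'$ range over multi-indices of length at most $K$; there are none if $K<0$. The functionals $\gamma_\alpha(g)=\partial^\alpha\hat g(0)/\alpha!$ are bounded on $X$, and are represented by $\gamma_\alpha^*=(ix)^\alpha/\alpha!\in X^*$. Let $\hat p_\alpha=\xi^\alpha\chi(|\xi|)$, $\Pi_\alpha g=\gamma_\alpha(g)p_\alpha$ and $\Pi=I-\sum\Pi_\alpha$. Define
\[
J(\zeta)=\zeta^w\Pi+\sum_\alpha\zeta^{w_\alpha}\Pi_\alpha,\qquad w_\alpha=\min\{w,\tfrac n2-m+|\alpha|\},\qquad J^\sharp(\zeta)=J(\bar\zeta)^* .
\]
For the present $\nu$ we have $w_\alpha=\frac n2-m+|\alpha|$. A \emph{rational function} is a polynomial, possibly operator valued, divided by a scalar polynomial.

\begin{theorem}\label{exp}
There is $\lambda_0>0$ such that $I+VR_0(\zeta)$ is invertible on $X$ for $0<|\zeta|<\lambda_0$ and $\arg\zeta\in\{0,\frac\pi{2m}\}$. Moreover, in $\B(X^*,X)$,
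\[
J(\lambda)T(\lambda)J^\sharp(\lambda)=r(\log\lambda)+O_L(\lambda^\eps),\qquad0<\lambda<\lambda_0,
\]
where $r$ is rational and bounded at infinity. If $n$ is odd, $r$ is constant.
\end{theorem}

\begin{proposition}\label{exp2}
Let $\beta>n+4w$ and $\eta\in C_c^\infty$, and suppose that $\widehat{W^*\eta}$ is bounded near $0$. Then near $0$,
\[
\widehat{W^*\eta}(\xi)=\sum_Yr_Y(\log|\xi|)Y(\hat\xi)+\hat e(\xi).
\]
The sum is over finitely many orthonormal spherical harmonics. The $r_Y$ are rational and bounded at infinity, and are constant if $n$ is odd. Finally, $\|\psi_je\|_1\lesssim2^{-j\delta}$ for large $j$ and some $\delta>0$.
\end{proposition}

\subsection{Two key lemmas}
Let $\cY$ be the space with norm $\|u\|_\cY=\|\<D\>^{1/4-2m}u\|_1+\|\chi_*u\|_X$. It contains the distributions $D^\alpha\delta_0$. Put
\[
\Theta_\Lambda g=\Lambda^{-n}g(\cdot/\Lambda),\qquad\rho_\Lambda g=\Theta_\Lambda g-\sum_\alpha\Lambda^{|\alpha|}\gamma_\alpha(g)D^\alpha\delta_0 .
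\]
Thus $\widehat{\rho_\Lambda g}$ is $\hat g(\Lambda\xi)$ minus its Taylor polynomial.

\begin{lemma}\label{tay}
For $0<\Lambda\le1$ we have $\|\rho_\Lambda g\|_\cY\lesssim\Lambda^\nu\|g\|_X$. The bound $\|\chi_*\rho_\Lambda g\|_X\lesssim\Lambda^\nu\|g\|_X$ holds for any noninteger $\nu<\sigma-\frac n2$, with $K=\lfloor\nu\rfloor$.
\end{lemma}

\begin{lemma}\label{dyad}
Let $\Lambda\gtrsim1$. Let $Z(\lambda)$ be $C^L$ on $[\Lambda/3,3\Lambda]$, with derivatives of order $0,\dots,L$ bounded by $M$. Put
\[
\cW_\psi[Z]=\int R_0(\lambda)Z(\lambda)\psi(\lambda/\Lambda)\,dE(\lambda).
\]
\emph{(i)} If $Z$ takes values in $\B(X^*,X)$, the norms of $\cW_\psi[Z]$ in $\B(L^1)$ and $\B(L^\infty,L^\infty+L^1)$ are $O(M\Lambda^{n/2+2-2m})$. If $n<4m$, so is its norm in $\B(L^\infty)$. If $Z$ is constant, these bounds improve by a factor $\Lambda^{-1}$.

\emph{(ii)} If $\Lambda=1$ and $Z$ takes values in $\B(X^*,\cY)$, the first two norms are $O(M)$. Also, $R_0(1)$ maps $\cY$ to $L^\infty+L^1$.

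\emph{(iii)} If $Z$ is multiplication by a function $V_1=O(\<x\>^{-\beta})$, the norm in $\B(L^2)$ is $O(\Lambda^{1-2m})$. If in addition $n<4m$ and $\hat V_1=0$ on $|\xi|<8\Lambda$, the norms in $\B(L^1)$ and $\B(L^\infty)$ are $O(\Lambda^{n/2-2m})$.
\end{lemma}

\section{Low energy estimates}\label{s3}
Fix a large $j_0$ with $2^{-j_0}<\lambda_0/4$, and put $W^L=W\chi_{j_0}$. Let $A_{j_0}=\{|x|\le2^{j_0}\}$, and $A_i=\{2^{i-1}<|x|\le2^i\}$ for $i>j_0$.

\subsection{Reduction to a model operator}
With $r$ as in Theorem \ref{exp}, define
\[
t_\lambda(\xi,\omega)=\sum_{\alpha,\alpha'}t_{\alpha\alpha'}(\lambda)\xi^\alpha\omega^{\alpha'},\qquad t_{\alpha\alpha'}(\lambda)=\gamma_\alpha\big(r(\log\lambda)\gamma_{\alpha'}^*\big)=O_\infty(1),
\]
\[
\M[\theta]f(x)=(2\pi)^{-n}\int\theta(|\xi|)\,\big(t_{|\xi|}(D,\hat\xi)G\big)(|\xi|x)\,\hat f(\xi)\,d\xi .
\]

\begin{proposition}\label{red}
\emph{(i)} Let $j\ge j_0$, $R=2^j$ and $\cE_j=(W-I)\psi(R|D|)+\M[\psi(R\,\cdot)]$. Then
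\[
\|\cE_j\|_{\B(L^1)}+\|\mathbf 1_{|x|>R}\,\cE_j\|_{\B(L^\infty)}\lesssim R^{-\eps}.
\]
For every ball $Q$ of radius $R$,
\begin{equation}\label{av}
\avg_Q|\cE_jf|\lesssim R^{-\eps}\|f\|_\infty,\qquad\avg_Q|W\psi(R|D|)f|\lesssim\|f\|_\infty .
\end{equation}
\emph{(ii)} Uniformly in $\omega\in\Sp$,
\begin{align*}
\varphi(x/\lambda,\lambda\omega)&=e^{ix\omega}-t_\lambda(D,\omega)G(x)+O(\lambda^\eps)&&\text{in }L^\infty+L^1,\\
\lambda^{n-2m}\mathcal F\big(V\varphi(\cdot,\lambda\omega)\big)(\lambda\xi)&=t_\lambda(\xi,\omega)+O(\lambda^\eps)&&\text{for }|\xi|\le2 .
\end{align*}
\end{proposition}
\begin{proof}
Let $\Lambda=1/R$. By \eqref{stat}, dilation by $\Lambda$ turns $(W-I)\psi(R|D|)$ into $-\cW_\psi[Z]$ at unit frequency, where
\[
Z(\tau)=\Lambda^{n-2m}\Theta_\Lambda T(\Lambda\tau)\Theta_\Lambda^*\chi_*=A\,(JTJ^\sharp)(\Lambda\tau)\,(\chi_*A)^*,
\qquad A=\Lambda^{\frac n2-m}\Theta_\Lambda J(\Lambda\tau)^{-1}.
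\]
Since $\|J(\lambda)^{-1}\|\lesssim\lambda^{-w}$, Lemma \ref{tay} gives
\[
Ag=\sum_\alpha\tau^{-w_\alpha}\gamma_\alpha(g)D^\alpha\delta_0+O(\Lambda^\eps\|g\|_X)\quad\text{in }\cY,
\]
together with all $\tau$-derivatives. By Theorem \ref{exp}, $Z=Z^0+O(\Lambda^\eps)$ in $C^L([\frac13,3];\B(X^*,\cY))$, where
\[
Z^0(\tau)h=\sum_{\alpha,\alpha'}\tau^{-w_\alpha-w_{\alpha'}}t_{\alpha\alpha'}(\Lambda\tau)\,(D^{\alpha'}\chi_*h)(0)\,D^\alpha\delta_0 .
\]
Now $R_0(\tau)Z^0(\tau)e_{\tau\omega}=(t_{\Lambda\tau}(D,\omega)G)(\tau x)$, so $\cW_\psi[Z^0]$ is the dilate of $\M[\psi(R\,\cdot)]$. Lemma \ref{dyad}(ii) yields the $L^1$ bound and \eqref{av}. Applying $Z(1)$ to $e_\omega$, with $\Lambda=\lambda$, yields (ii).

Let $u_k=W\psi^{[k]}(R|D|)f$, and let $y_k$ be $\cE_jf$ formed with $\psi^{[k]}$. By \eqref{av} and Lemma \ref{ell}, $|u_k|\lesssim\|f\|_\infty$ for $|x|>R/2$. There we have $R^{2m}H_0y_k=y_{k+1}-R^{2m}Vu_k$, and the last term is $O(R^{2m-\beta}\|f\|_\infty)$. A second use of \eqref{av} and Lemma \ref{ell} gives the $L^\infty$ bound.
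\end{proof}

From now on $\cE_j$ is formed with $\psi(R|D|)=\psi_j$. By (ii) and (F3), $S(\lambda)-I$ equals, up to $O(\lambda^\eps)$, a nonzero constant times the operator with kernel $t_\lambda|_{\Sp\times\Sp}$. This kernel is rational in $\log\lambda$ and lies in a fixed finite dimensional space. Hence $S(0)$ exists, and
\begin{equation}\label{D2}
\eqref{D}\iff t_\lambda|_{\Sp\times\Sp}=O_\infty(|\log\lambda|^{-2}).
\end{equation}
For odd $n$, $t_\lambda=t$ is independent of $\lambda$, and \eqref{D} means $S(0)=I$.

\subsection{The model operator}
Let $\M=\M[\chi(2^{j_0}\cdot)]$, with kernel $k(x,y)$. Put $\theta_i(\lambda)=\chi(2^{j_0}\lambda)-\chi(2^i\lambda)$ and $\M^{out}=\sum_i\mathbf 1_{A_i}\M[\theta_i]$. For $x\in A_i$ with $i>j_0$, define
\begin{align*}
\cH(x,y)&=\frac{c_1c_2}{(2\pi)^n}\,\frac{\mathbf 1_{2^{i-2}<|y|\le2^{i+1}}}{(|x||y|)^{\frac{n-1}2}}\int_0^\infty e^{i\lambda(|x|-|y|)}\theta_i(\lambda)t_\lambda(\hat x,\hat y)\,d\lambda,\\
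\cK(x,y)&=k(x,0)\mathbf 1_{|y|\le2^{i-2}} .
\end{align*}
Both kernels are set to zero for $x\in A_{j_0}$.

\begin{proposition}\label{model}
\emph{(i)} $\M^{out}-\cH\in\B(L^p)$ for $1<p\le\infty$.

\emph{(ii)} $\M-\cH-\cK\in\B(L^1)$, and $|\cK(x,y)|\lesssim|x|^{-n}$.

\emph{(iii)} $\cH$ is of weak type $(1,1)$ and is bounded on $L^p$ for $1<p<\infty$. Each of $\cH\in\B(L^1)$ and $\cH\in\B(L^\infty)$ is equivalent to \eqref{D}.
\end{proposition}
\begin{proof}
For $x\in A_i$ the kernel of $\M^{out}$ is
\[
k^{out}(x,y)=(2\pi)^{-n}\sum_{\alpha,\alpha'}\int_0^\infty\theta_i(\lambda)\lambda^{n-1}t_{\alpha\alpha'}(\lambda)(D^\alpha G)(\lambda x)\,\Omega_{\alpha'}(\lambda y)\,d\lambda .
\]
Here $\lambda\ge2^{-i}$, so \eqref{G1} applies, and the phases are $\lambda(|x|\pm|y|)$. Integrating by parts $n+2$ times gives
\begin{align}
|k^{out}|+2^i|\nabla_yk^{out}|&\lesssim2^{-in},&&|y|\le2^{i-2},\label{k1}\\
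|k^{out}|&\lesssim2^{2i}|y|^{-n-2},&&|y|>2^{i+1}.\notag
\end{align}
In the remaining region the phase $|x|+|y|$ contributes $O(2^{-in})$. For the phase $|x|-|y|$, the leading terms of \eqref{G1} and \eqref{Om} give $\cH$. The other terms have amplitude $2^{-in}O_\infty(\lambda^{-1})$, and contribute
\[
O\Big(2^{-in}\Big(1+\log_+\frac{2^i}{||x|-|y||}\Big)\Big).
\]
So $k^{out}-\cH$ is admissible in the region $|y|>2^{i-2}$. The kernel $|x|^{-n}\mathbf 1_{|y|\le|x|}$ is of weak type $(1,1)$ and bounded on $L^\infty$. This proves (i).

By \eqref{G0}, $k^{in}=k-k^{out}$ is the Fourier transform in $\xi$ of $|x|^{-n/2}$ times a symbol of order $-n/2$ supported in $|\xi|\le2^{1-i}$. Hence
\[
|k^{in}|\lesssim|x|^{-\frac n2}(2^i+|y|)^{-\frac n2},\qquad|\nabla_yk^{in}|\lesssim|x|^{-\frac n2}2^{-i(\frac n2+1)} .
\]
The first bound has a uniformly bounded integral over $|x|\le4|y|+2^{j_0}$. The second bound and \eqref{k1} give $|k(x,y)-k(x,0)|\lesssim|y||x|^{-n-1}$ for $i>j_0$ and $|y|\le2^{i-2}$. This proves (ii).

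On each $A_i$, the operator $\cH$ is a finite sum of operators of the following form: average $f$ against a monomial over spheres, then apply the multiplier $\theta_it_{\alpha\alpha'}$ in the radial variable. These multipliers satisfy Mikhlin's condition on $\R$ uniformly in $i$. The radial weights are comparable to constants, and the input annuli have bounded overlap. This gives the weak type and $L^p$ bounds.

Let $s_i(r,\omega',\omega)=\int_0^\infty e^{i\lambda r}\theta_i(\lambda)t_\lambda(\omega',\omega)\,d\lambda$. If \eqref{D} holds, then \eqref{D2} and a dyadic decomposition give $\|s_i\|_{L^1_r}\lesssim\sum_jj^{-2}$. So $\cH$ is admissible.

Conversely, let $\cH$ be bounded on $L^1$ or on $L^\infty$. Fix $y$, respectively $x$, on the sphere of radius $\frac342^i$, and integrate $|\cH|$ in the other variable. This bounds $s_i$ in $L^1(\{|r|<2^{i-2}\}\times\Sp\times\Sp)$, uniformly in $i$. For larger $r$ we use $|s_i|\lesssim2^ir^{-2}$. Hardy's inequality states that $\int_0^\infty|\hat s|\,d\lambda/\lambda\lesssim\|s\|_1$ when $\hat s$ is supported in $[0,\infty)$. It bounds $\int\theta_i\|t_\lambda\|_{L^1(\Sp\times\Sp)}\,d\lambda/\lambda$ uniformly in $i$, and \eqref{D} follows.
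\end{proof}

\subsection{Estimates inside one wavelength}
For a chain at scale $R$ put
\[
N=\sum_{|k|\le k_0}\avg_{|x|\le8R}|u_k|,\qquad v_k=\chi(|x|/R)u_k,
\]
where $k_0$ is a large fixed integer.

\begin{proposition}\label{inner}
Let $b\in(-m,n)\setminus\Z$. Suppose that $b>a_H$ or that $\N_b=\{0\}$. Then
\[
|u_0(x)|\lesssim(R/\<x\>)^bN,\qquad|x|\le2R .
\]
\end{proposition}
\begin{proof}
Lemma \ref{ell} gives $|u_k|\lesssim(R/\<x\>)^nN$ for $|x|\le2R$. It also shows that $q_k=[H_0,\chi(|x|/R)]u_k$, which is supported in $R\le|x|\le2R$, is $O(R^{-2m}N)$. From $Hv_k=R^{-2m}v_{k+1}+q_k$ we obtain two facts, valid for any real $b$ and $d$:
\begin{align}
\|Hv_k\|_{b+2m,\infty}&\lesssim R^bN\quad\text{if }|u_{k+1}|\lesssim(R/\<x\>)^{b+2m}N\text{ for }|x|\le2R,\label{i1}\\
|\<v_k,\phi\>|&=R^{2m}|\<q_{k-1},\phi\>|\lesssim R^{n-d}N\quad\text{if }\phi\in\N_d .\label{i2}
\end{align}
If $b>a_H$, an element of $\N_b$ of order $d$ has $d>b>\min(d,n-d)$, so $d>n-b$. Thus in both cases $\N_b\subset\N_d$ for some $d>n-b$. Apply Lemma \ref{fred} with the $\eta_l$ a basis of $\N_b$. By \eqref{i1} and \eqref{i2}, the claimed bound for $u_k$ with exponent $b$ follows from the bound for $u_{k+1}$ with exponent $b+2m$. The hypothesis on $b$ passes to $b+2m$, and after finitely many steps the exponent is at least $n$, where the bound is known.
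\end{proof}

Summing Proposition \ref{red} over $j$ gives
\begin{align}
W^L&=\chi_{j_0}-\M+\sum_{j\ge j_0}\cE_j\label{dec1}\\
&=W^{in}-\M^{out}+\sum_i\mathbf 1_{A_i}(\chi_{j_0}-\chi_i)+\sum_{j\ge j_0}\mathbf 1_{|x|>2^j}\cE_j,\label{dec2}
\end{align}
where $W^{in}=\sum_i\mathbf 1_{A_i}W\chi_i$. The last two sums in \eqref{dec2} are bounded on $L^p$ for $1<p\le\infty$, by the maximal theorem and Proposition \ref{red}.

\begin{theorem}\label{low}
$W^L$ is of weak type $(1,1)$. It is bounded on $L^p$ if $1<p\le2$ or $2<p<n/a_H$.
\end{theorem}
\begin{proof}
The weak type bound follows from \eqref{dec1} and Proposition \ref{model}. Interpolation with $L^2$ covers $1<p\le2$.

Let $2<p<n/a_H$. By \eqref{dec2} it suffices to bound $W^{in}$. Let $N_j$ be the quantity $N$ for the chain with $R=2^j$ and $u_0=W\psi_jf$. Then $\sup_jN_j\lesssim\|f\|_\infty$ by \eqref{av}. Since $W$ is an isometry, $\sum_j2^{jn}N_j^2\lesssim\|f\|_2^2$. By interpolation, $\sum_j2^{jn}N_j^p\lesssim\|f\|_p^p$. Choose a noninteger $b\in(a_H,n/p)$. Proposition \ref{inner} gives
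\[
\|W\chi_if\|_{L^p(A_i)}\lesssim\sum_{j\ge i}2^{-(j-i)(n/p-b)}\,2^{jn/p}N_j,
\]
and Young's inequality on $\ell^p$ completes the proof.
\end{proof}

\section{High energy estimates}\label{s4}
\begin{theorem}\label{high}
The projection $I-P_{ac}(H)$ has finite rank, and $W^H=W-W^L$ is bounded on $L^p$ for $1<p<\infty$. Under the hypotheses of Theorem \ref{end}, $W^H$ is also bounded on $L^1$ and $L^\infty$.
\end{theorem}
We use the following result \cite[Theorem 2.1]{EG22}. Let $n>2m$, $1\le p\le\infty$ and $0<\delta\ll1$. Then the $l$-th Born term of $W$ has norm at most $(C\|V\|_*)^l$ on $L^p$. Here $\|V\|_*$ is $\|\<x\>^{\frac{4m+1-n}2+\delta}V\|_2$ if $n<4m-1$, is $\|\<x\>^{1+\delta}V\|_{H^\delta}$ if $n=4m-1$, and is the norm in Assumption \ref{A}(ii) if $n\ge4m$.

\begin{proof}
\emph{Step 1: eigenvalues.} If $Hu=\zeta^{2m}u$ with $0\ne u\in L^2$ and $\zeta\ne0$, then $Vu$ is a nonzero element of the kernel of $I+VR_0(\zeta)$. By Theorem \ref{exp}, (F1) and (F2), there are finitely many nonzero eigenvalues. The zero eigenfunctions lie in $\N$ by Lemma \ref{ell}, and $\N$ is finite dimensional by Lemma \ref{fred}. This proves the first claim.

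\emph{Step 2: bounded frequencies.} Let $P_+$ project onto the eigenfunctions with positive eigenvalue. Its range lies in $X$ by (F2). Choose $c$ larger than all eigenvalues, and put $\tilde V=V-cP_+$ and $\tilde H=H_0+\tilde V$. Then $\tilde H$ has no positive eigenvalue. It agrees with $H$ on $\ker P_+$, and $P_+e^{-itH_0}\to0$ strongly, so it has the same wave operators as $H$.

Suppose that $g+\tilde VR_0(\lambda)g=0$ with $g\in X$. Then $\<R_0(\lambda)g,g\>$ is real, so $\hat g$ vanishes on $|\xi|=\lambda$. By (F2), $R_0(\lambda)g$ is an $L^2$ solution of $\tilde Hu=\lambda^{2m}u$, and so $g=0$. Thus $(I+\tilde VR_0(\lambda))^{-1}\tilde V$ exists and is $C^L$ for all $\lambda>0$. For each fixed $\Lambda$, \eqref{stat} and Lemma \ref{dyad}(i) show that $W\psi(|D|/\Lambda)$ maps $L^1$ to $L^1$ and $L^\infty$ to $L^\infty+L^1$. Lemma \ref{ell}, applied to the functions $W\psi^{[k]}(|D|/\Lambda)f$ on unit balls, improves the second target to $L^\infty$.

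\emph{Step 3: large dyadic $\Lambda$.} Write
\[
T=\sum_{l<l_0}(-VR_0)^lV+Z_{l_0},\qquad Z_l=(-VR_0)^lT .
\]
The terms of the sum produce the Born terms. By (F1), the derivatives of $Z_l$ of order at most $L$ are $O(\lambda^{l(1-2m)})$.

Let $n\le4m-1$ and take $l_0=1$. By Lemma \ref{dyad}(i), $\cW_\psi[Z_1]$ is $O(\Lambda^{5/2-2m})$ on $L^1$ and $L^\infty$, which is summable. The term $\cW_\psi[V]$ is $O(\Lambda^{n/2+1-2m})$, which is summable if $n\le4m-3$. For $n=4m-2$, and for $n=4m-1$ with the smoothness condition, the first Born term is bounded by the quoted theorem.

For $n=4m-1$ without smoothness, put $V'=\chi(|D|/8\Lambda)V$. Then $\|V'\|_*\lesssim\Lambda^\delta$. The quoted theorem for $V'$, and Lemma \ref{dyad}(iii) for $V-V'$, show that $\cW_\psi[V]$ is $O(\Lambda^\delta)$ on $L^1$ and $L^\infty$ for every small $\delta$. It is $O(\Lambda^{1-2m})$ on $L^2$. By interpolation it is summable on $L^p$ for $1<p<\infty$.

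Finally let $n\ge4m$. The quoted theorem bounds all Born terms. For large $l_0$, the tail $\cW_\psi[Z_{l_0}]$ is summable on $L^1$ by Lemma \ref{dyad}(i). For $L^\infty$ we use
\[
H_0\cW_\psi[Z_l]=\Lambda^{2m}\cW_{\psi^{[1]}}[Z_l]-V\cW_\psi[Z_{l-1}] .
\]
Apply Lemma \ref{ell} with $r=1/\Lambda$ to the vectors $u_k=(\cW_{\psi^{[k-l]}}[Z_{l_0-l}]f)_{0\le l\le k}$. Their averages are $O(\Lambda^{3n/2+(l_0-n-1)(1-2m)}\|f\|_\infty)$, which is summable for large $l_0$.
\end{proof}

\section{Proofs of the main results}\label{s5}
\subsection{Proof of Theorem \ref{main}}
A solution of order $d$ lies in $L^{p,\infty}\setminus L^{p'}$ exactly when $n/p\le d\le n/p'$. For $p>2$, such an order occurs exactly when $p\ge n/a_H$. So the two forms of the condition agree. Sufficiency follows from Theorems \ref{low} and \ref{high}.

Suppose that $W\in\B(L^p)$ with $2<p<\infty$, and that $\phi$ has order $d\in[n/p,n/p']$. We already know that $W^*\in\B(L^q)$ for $2\le q<\infty$. Hence $P=I-WW^*$ is bounded on $L^p$ and $L^{p'}$. It is the finite rank projection onto the eigenfunctions, so these all lie in $L^p\cap L^{p'}$. Since $\phi\notin L^{p'}$, it is not an eigenfunction. Thus $d\le n/2$.

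Let $n/d<q<\infty$, so that $\phi\in W^{2m,q}$. For $f\in\mathcal S$, both $Wf$ and $HWf=WH_0f$ lie in $L^{q'}$. Therefore $\<W^*\phi,H_0f\>=\<\phi,HWf\>=0$. So $W^*\phi$ is a polyharmonic function in $L^q$, and $W^*\phi=0$.

If $p>n/d$, take $q=p$. Then $\phi=P\phi\in L^2$, a contradiction.

If $p=n/d$, let $\phi_R=\mathbf 1_{|x|\le R}\phi$. Then
\[
\|W^*\phi_R\|_2\lesssim R^{\frac n2-d},\qquad\|W^*\phi_R\|_q=\|W^*(\phi-\phi_R)\|_q\lesssim R^{\frac nq-d}.
\]
By H\"older's inequality $\|W^*\phi_R\|_p\lesssim1$, so $\|\phi_R-P\phi_R\|_p\lesssim1$. But $\|\phi_R\|_p\to\infty$, and $\phi_R/\|\phi_R\|_p$ tends weakly to zero. Hence $\|P\phi_R\|_p=o(\|\phi_R\|_p)$, again a contradiction.\qed

\subsection{The endpoint $p=1$}
Theorem \ref{end}(i) follows from Theorems \ref{low} and \ref{high}. By \eqref{dec1} and Proposition \ref{model},
\begin{equation}\label{L1}
W+\cH+\cK\in\B(L^1).
\end{equation}
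The kernels $\cH$ and $\cK$ have disjoint supports. So $W\in\B(L^1)$ if and only if both are bounded on $L^1$, that is, if and only if \eqref{D} holds and $k(\cdot,0)\in L^1$. For $f\in C_c^\infty$, the function $\cH f$ is bounded with compact support, and $\cK f(x)=k(x,0)\int f$ for large $|x|$. This proves Theorem \ref{end}(ii).

For odd $n$, the Fourier transform of $(2\pi)^nk(\cdot,0)$ is
\[
\sum_l\bar t_l(\xi)\int_0^\infty\frac{\chi(2^{j_0}\lambda)\lambda^{2m-1-l}}{|\xi|^{2m}-\lambda^{2m}-i0}\,d\lambda .
\]
Away from the origin this is a smooth symbol of negative order. Recall that $\mathrm{p.v.}\int_0^\infty u^{s-1}(1-u)^{-1}du=\pi\cot\pi s$ for $0<s<1$. Hence near the origin the transform equals
\[
\bar t_0\log|\xi|+\frac\pi{2m}\sum_{l\ge1}\Big(i-\cot\frac{\pi l}{2m}\Big)\bar t_l(\hat\xi)
\]
plus a smooth function. So $k(\cdot,0)\in L^1$ exactly when $\bar t_0=0$ and the sum is constant. If $S(0)=I$, then $\sum_l\bar t_l=0$ on $\Sp$. This proves Theorem \ref{odd}(i).\qed

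\subsection{The endpoint $p=\infty$}
By \eqref{dec2}, Proposition \ref{model} and Theorem \ref{high}, the operator $W-W^{in}+\cH$ is bounded on $L^\infty$. If $W$ is bounded on $L^\infty$, then so is $W^{in}$, by its definition. Hence
\begin{equation}\label{Linf}
W\in\B(L^\infty)\iff\eqref{D}\text{ holds and }W^{in}\in\B(L^\infty).
\end{equation}
Below, $\|f\|_\infty\le1$, and we use the chain with $R=2^j$ and $u_0=W\psi_jf$. It has $N\lesssim1$ by \eqref{av}. If $a_H=0$ or $n\le2m$, Proposition \ref{inner} applies to $u_1$ with $b=\frac14$ or $b=\frac n2+\frac14$ respectively. In both cases \eqref{i1} gives
\begin{equation}\label{Hv}
\|Hv_0\|_{2m-1/4,\infty}\lesssim R^{-1/4}.
\end{equation}

\begin{proof}[Proof of Theorem \ref{end}(iii)]
We first show that $a_H=0$ implies $\M=0$. By Propositions \ref{red}(ii) and \ref{inner} and Lemma \ref{ell}, we have $|\varphi(x,\lambda\omega)|\lesssim\lambda^{-1/4}$ for all $x$. Since $n>2m$, Proposition \ref{red}(ii) gives $t_\lambda(\xi,\omega)=O(\lambda^\eps)$ for $|\xi|\le2$. Being rational in $\log\lambda$, it vanishes. Thus $\M=0$, \eqref{D} holds, and $W\in\B(L^1)$.

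If $W\in\B(L^\infty)$, then $a_H=0$ by interpolation and Theorem \ref{main}. So $\N$ consists of eigenfunctions, and $I-WW^*$ is bounded on $L^1$. Hence $\N\subset L^1$.

Conversely let $\N\subset L^1$. Then $\N=\N_{n+1/2}$ and $a_H=0$. By Lemma \ref{asym}, $\N_{-1/4}=\N+\mathbb C\phi_0$, where either $\phi_0=0$ or $\phi_0=1+O(|x|^{-1/2})$. We may take $\phi_0$ orthogonal to $\N$. If $\phi_0\neq0$, choose $\eta_0\in C_c^\infty$ with $\<\phi_0,\eta_0\>=1$; otherwise put $\eta_0=0$. Let $\mu_j=\<v_0,\eta_0\>$. Apply Lemma \ref{fred} with $b=-\frac14$ to $v_0-\mu_j\phi_0$, using $\eta_0$ and a basis of $\N$. By \eqref{Hv}, and \eqref{i2} with $d=n+\frac12$,
\begin{equation}\label{loc1}
|W\psi_jf(x)-\mu_j\phi_0(x)|\lesssim(\<x\>/R)^{1/4},\qquad|x|\le R .
\end{equation}
If $\phi_0=0$, summing over $j\ge i$ bounds $W^{in}$. Otherwise, taking $|x|=R$ shows that $\mu_j=O(1)$. Now average \eqref{loc1} over $|x|\le R^{1-\delta}$, with $\delta=\eps/2n$. By \eqref{av}, the mean of $|(W-I)\psi_jf|=|\cE_jf|$ over this ball is $O(R^{-\eps/2})$. Hence $\mu_j=\psi_jf(0)+O(R^{-\delta/4})$, and $\sum_{j\ge i}\mu_j=\chi_if(0)+O(1)$ is bounded. Summing \eqref{loc1} again bounds $W^{in}$.
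\end{proof}

\begin{proof}[Proof of Theorem \ref{end}(iv) and Theorem \ref{odd}(ii)]
Necessity in Theorem \ref{end}(iv) follows from \eqref{Linf} and duality. For sufficiency we must bound $W^{in}$.

Let $W^*\eta\in L^1$, and use Proposition \ref{exp2}. For nonconstant $Y$, the truncations of the kernel $\overline{Y(\hat\xi)}|\xi|^{-n}$ have uniformly bounded Fourier transforms. Testing $\widehat{W^*\eta}$ against them shows that $\int_\delta^{2^{-j_0}}r_Y(\log\lambda)\,d\lambda/\lambda$ is bounded as $\delta\to0$. Hence $r_Y(\log\lambda)=O(|\log\lambda|^{-2})$ for these $Y$. It follows that
\[
\|\psi_jW^*\eta-z_j\psi_j\delta_0\|_1\lesssim j^{-2},
\]
where $z_j$ is the value of the radial term at $|\xi|=2^{-j}$. We have $z_j=z+O(j^{-1})$ with $z=\widehat{W^*\eta}(0)$, and $z_j-z_{j-1}=O(j^{-2})$. Summation by parts gives
\begin{equation}\label{tail}
\|\chi_iW^*\eta-z\chi_i\delta_0\|_1\lesssim1/i .
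\end{equation}

By Lemma \ref{asym}, $\N_{-1/4}$ has a basis $\phi_1,\dots,\phi_r$ of bounded functions, except that possibly $\phi_1=\log|x|+O(1)$ at infinity. Choose $\eta_l\in C_c^\infty$ dual to this basis, and increase $j_0$ so that they are supported in $A_{j_0}$. Apply Lemma \ref{fred} to $v_0-\sum_l\<v_0,\eta_l\>\phi_l$. By \eqref{Hv},
\begin{equation}\label{loc2}
\Big|W\psi_jf(x)-\sum_l\phi_l(x)\<f,\psi_jW^*\eta_l\>\Big|\lesssim(\<x\>/2^j)^{1/4},\qquad|x|\le2^j .
\end{equation}
Summing over $j\ge i$, we get $|W\chi_if|\lesssim1+\sum_l|\phi_l|\,\|\chi_iW^*\eta_l\|_1$ on $A_i$. The bounded $\phi_l$ contribute $O(1)$. If $\phi_1$ is unbounded, then \eqref{loc2} at $|x|=2^j$ gives $\|\psi_jW^*\eta_1\|_1\lesssim1/j$. Thus $\widehat{W^*\eta_1}(0)=0$, and by \eqref{tail} the term with $l=1$ is $O(1)$ as well. This proves Theorem \ref{end}(iv).

For odd $n$ the $r_Y$ are constants, and $(1-\chi_{j_0})W^*\eta\in L^1$ by Theorem \ref{high}. So Proposition \ref{exp2} shows that $W^*\eta\in L^1$ exactly when $\widehat{W^*\eta}(\xi)=\<\eta,\varphi(\cdot,\xi)\>$ has a limit at $0$. This is Theorem \ref{odd}(ii).
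\end{proof}

\subsection{Proof of Corollary \ref{reg}}
By \eqref{L1} and \eqref{Linf}, it suffices to prove that $S(0)\ne I$. Fix $\omega$, let $t=\lim_{\lambda\to0}t_\lambda(\cdot,\omega)$, and put $\varphi^0=e^{ix\omega}-t(D)G$. Proposition \ref{inner} with $b=-\ell-\frac12$, together with Proposition \ref{red}(ii), gives
\begin{equation}\label{van}
|\varphi^0(x)|\lesssim|x|^{\ell+1/2},\qquad|x|\le1 .
\end{equation}
Test the equation $(H_0-1)\varphi^0=-t(D)\delta_0$ against $\eta(x/r)$ and let $r\to0$. This shows that $\deg t\le2m-n-\ell-\frac12$, so $\deg t\le\ell+1$.

Suppose that $S(0)=I$. Then $t=(|\xi|^2-1)q$ with $\deg q\le\ell-1$. Hence $t(D)G=q(D)G_1$, where $G_1=(-\Delta-1)G$ is radial and decays exponentially.

If $n\ge2$, then on each sphere $|x|=r$ the function $q(D)G_1$ is orthogonal to the spherical harmonics of degree $\ell$. The component of $e^{ix\omega}$ of that degree has size comparable to $r^\ell$. This contradicts \eqref{van}.

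If $n=1$, then $\ell=m-1$. On $x>0$, $\varphi^0$ is $e^{ix\omega}$ plus a combination of $m-1$ distinct decaying exponentials. By the Vandermonde determinant it cannot vanish to order $m$ at $0$. This again contradicts \eqref{van}.\qed

\section{Proof of Lemmas \ref{tay} and \ref{dyad}}\label{s6}
\subsection{Proof of Lemma \ref{tay}}
If $\nu<0$ there are no Taylor terms, and we run the argument with $\nu$ replaced by $0$. For a kernel $\kappa$ put $\Delta_h\kappa=\kappa(\cdot-h)-\sum_\alpha(-h)^\alpha\partial^\alpha\kappa/\alpha!$. Then
\[
\kappa*\rho_\Lambda g=\int(\Delta_{\Lambda z}\kappa)\,g(z)\,dz,\qquad\int|z|^\nu|g(z)|\,dz\lesssim\|g\|_X .
\]
The kernel of $\<D\>^{1/4-2m}$ belongs to the Besov space $B^\nu_{1,\infty}$, because $\nu<2m-\frac14$. So $\|\Delta_h\kappa\|_1\lesssim|h|^\nu$, which gives the $L^1$ bound.

For the Schwartz kernel of $\chi_*$, we have $\|\Delta_h\kappa\|_X\lesssim|h|^\nu$ when $|h|\le1$. When $|h|>1$, the Taylor terms obey the same bound. What remains is $\chi_*\Theta_\Lambda(g\mathbf 1_{|z|>1/\Lambda})$, whose norm in $X$ is $O(\Lambda^{\sigma-n/2}\|g\|_X)$.\qed

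\subsection{Proof of Lemma \ref{dyad}}
Let $U(t)$ denote any operator $e^{-it|D|}\theta(|D|/\Lambda)$ with $\theta\in C_c^\infty(\frac15,5)$. By stationary phase its kernel satisfies, for all $N$,
\[
|U(t,x)|\lesssim\Lambda^n\<\Lambda t\>^{-\frac{n-1}2}\<\Lambda(|x|-|t|)\>^{-N}.
\]
We claim that
\begin{align}
\|U(t)g\|_1&\lesssim\<t\>^{\frac{n-1}2}\|g\|_X,\label{Ua}\\
\int_\R\<t\>^{\frac{n-1}2}\|U(t)f\|_{X^*}\,dt&\lesssim\Lambda^{\frac n2}\|f\|_1 .\label{Ub}
\end{align}
For \eqref{Ua}, split $g$ into pieces supported in unit balls. Their $L^2$ norms have sum $O(\|g\|_X)$. For a piece centered at $x_0$, use Cauchy--Schwarz on the shell $||x-x_0|-|t||\le2$, and the kernel bound off the shell.

For \eqref{Ub}, note that the integral of $\<z\>^{-2\sigma}$ over the sphere $|z-y|=r$ is at most $C\min(r,1)^{n-1}\<r-|y|\>^{n-1-2\sigma}$. Polar coordinates about $y$ give
\[
\|U(t,\cdot-y)\|_{X^*}\lesssim\Lambda^{\frac n2}\<t\>^{-\frac{n-1}2}\<|t|-|y|\>^{\frac{n-1}2-\sigma}.
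\]
Since $\sigma>\frac{n+1}2$, \eqref{Ub} follows.

Choose $\theta_1\in C_c^\infty(\frac15,5)$ equal to $1$ on $[\frac14,4]$. For $\lambda\in[\Lambda/3,3\Lambda]$ write
\[
R_0(\lambda)=\frac{\theta_1(|D|/\Lambda)}{2m|D|^{2m-1}}\;i\int_0^\infty e^{-it(|D|-\lambda)}\,dt+Q(\lambda).
\]
The symbol of $\Lambda^{2m}Q(\lambda)$ is a fixed smooth function of $(\xi/\Lambda,\lambda/\Lambda)$, of order $-2m$ in the first variable. Multiply $Z$ and $Q$ by a cutoff in $\lambda/\Lambda$ equal to $1$ on $[\frac12,2]$, and write them as $\int\hat Z(s)e^{-is\lambda}ds$ and $\int\hat Q(s)e^{-is\lambda}ds$. Then $\cW_\psi[Z]=\cW'+\cW''$, where
\[
\cW'=\Lambda^{1-2m}\int_0^\infty\!\!\int_\R U(t)\hat Z(s)U(s-t)\,ds\,dt,\qquad
\cW''=\iint\hat Q(s')\hat Z(s)U(s+s')\,ds\,ds' .
\]
Put $|||Z|||=\int\<s\>^{\frac{n-1}2}\|\hat Z(s)\|\,ds$. Since $L>\frac{n+1}2$, we have $|||Z|||\lesssim\Lambda M$. For constant $Z$ we may take $\hat Z=Z\delta_0$, so that $|||Z|||\le M$.

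(i) By \eqref{Ua} and \eqref{Ub}, both $\cW'$ and its adjoint have norm $O(\Lambda^{n/2+1-2m}|||Z|||)$ on $L^1$. Next, $|||Q|||$ is $O(\Lambda^{-2m})$ in $\B(L^1)$ and in $\B(L^2)$. If $n<4m$, it is $O(\Lambda^{n/2-2m})$ in $\B(L^2,L^\infty)$. Also
\[
\|U(t)f\|_{X^*}\lesssim\min\big\{\Lambda^{\frac n2}\|f\|_1,\ \<t\>^{\frac{n-1}2}\|f\|_\infty\big\},
\]
the second bound being dual to \eqref{Ua}. So $\cW''$ maps $L^1$ and $L^\infty$ into $L^1$ with norm $O(\Lambda^{n/2-2m}|||Z|||)$. If $n<4m$, it maps $L^\infty$ to $L^\infty$ with the same bound.

(ii) The same proof applies. Indeed $U(t)=U(t)\chi_*$, and $|||Q|||\lesssim1$ in $\B(\cY,L^1)$, because a symbol of order $-\frac14$ has an integrable kernel. The first part of $R_0(1)$ has a bounded kernel, so it maps $\cY$ to $L^\infty$.

(iii) The trace theorem and Plancherel's theorem in $t$ give $\int\|U(t)f\|_{X^*}^2dt\lesssim\|f\|_2^2$. Hence $\cW'$ is $O(\Lambda^{1-2m})$ on $L^2$, while $\cW''$ is $O(\Lambda^{-2m})$. Under the condition on $\hat V_1$, the function $V_1U(-t)f$ has frequencies at least $6\Lambda$. So $\cW'=0$, and the bounds for $\cW''$ apply.\qed

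\appendix
\section{The asymptotic expansions}\label{app}
Here $\nu$ may be any irrational number with $w+m-\frac n2<\nu<\sigma-\frac n2$. We define $K$ and $J$ accordingly, and put $\vartheta=\nu-(w+m-\frac n2)$. We write $\lambda=|\zeta|$ and $z=\zeta^{2m}$, and work on the rays $\arg\zeta\in\{0,\frac\pi{4m},\frac\pi{2m}\}$.

\subsection*{Step 1: a class of functions}
Let $\mathfrak P$ be the class of polynomials in $\log\zeta$ whose coefficients are Banach space valued functions of $\zeta^{1/2}$, meromorphic near $0$. Let $\mathfrak R$ be the class of quotients of such functions by nonzero scalar elements of $\mathfrak P$. Factoring out the lowest power of $\zeta$ shows that a nonzero $F\in\mathfrak R$ has the form
\[
F=\zeta^a\big(r(\log\zeta)+O(\lambda^{1/4})\big),\qquad a\in\tfrac12\Z,
\]
with $r\ne0$ rational, uniformly for $|\arg\zeta|<\pi$. So $\|F\|$ is comparable to $\lambda^a|\log\lambda|^e$ for some $e\in\Z$. With Cauchy's estimates we obtain the following principle.

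\smallskip
$(*)$ \emph{If $F\in\mathfrak R$ is $O(\lambda^c)$ on one ray, where $c\in\frac12\Z$, then on every ray $F=\zeta^c(r(\log\zeta)+O_\infty(\lambda^{1/4}))$, with $r$ rational and bounded at infinity.}

\subsection*{Step 2: the free resolvent}
We claim that
\begin{equation}\label{free}
R_0(\zeta)=\tilde R_0(\zeta)+J^\sharp\Gamma J,\qquad\Gamma=O_L(\lambda^\vartheta),\qquad\tilde R_0=\sum_lz^lC_l+\sum_{\alpha,\alpha'}f_{\alpha\alpha'}(\zeta)\gamma_\alpha^*\gamma_{\alpha'} .
\end{equation}
The first sum is finite, $C_l\in\B(X,X^*)$, $C_0$ is compact, and the $f_{\alpha\alpha'}\in\mathfrak P$ are scalar. No logarithms occur if $n$ is odd.

We compute $\<R_0g,h\>=(2\pi)^{-n}\int\hat g\bar{\hat h}\,(\rho-z)^{-1}d\xi$, where $\rho=|\xi|^{2m}$, block by block. For $g=p_{\alpha'}$ and $h=p_\alpha$ it vanishes unless $|\alpha+\alpha'|$ is even. It is then a multiple of
\[
\int_0^\infty\frac{\chi(r)^2r^{\mu-1}}{r^{2m}-z}\,dr,\qquad\mu=n+|\alpha+\alpha'| .
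\]
This is a holomorphic function of $z$ plus a multiple of $\zeta^{\mu-2m}$, with a factor $\log\zeta$ only if $2m$ divides $\mu$.

In the other blocks, at least one of $g,h$ lies in $\Pi X$. Put $\nu_g=\nu$ if $g\in\Pi X$, and $\nu_g=|\alpha|$ if $g=p_\alpha$. By Lemma \ref{tay},
\[
\|\chi(|\xi|/8)\hat g(2^{-k}\xi)\|_{H^\sigma}\lesssim2^{-k\nu_g}\|g\|_X,\qquad k\ge0 .
\]
The number $\mu=n+\nu_g+\nu_h$ is positive and irrational. With $N=\lfloor\mu/2m\rfloor$, write
\[
\frac1{\rho-z}=\sum_{l<N}\frac{z^l}{\rho^{l+1}}+\frac{z^N}{\rho^N(\rho-z)} .
\]
The terms of the sum give convergent integrals, which define the $C_l$. Decompose the last term dyadically in $\xi$. The piece with $|\xi|\sim2^{-k}$, together with $L$ of its derivatives $\lambda\partial_\lambda$, is bounded by
\[
C(2^k\lambda)^{2mN}2^{-k\mu}(\lambda+2^{-k})^{-2m}\|g\|_X\|h\|_X .
\]
For $2^k\lambda\sim1$ this follows from (F1) after scaling, and otherwise there is no singularity. The region $|\xi|\gtrsim1$ contributes $O_L(\lambda^{2mN})$. As $2mN<\mu<2m(N+1)$, the total is $O_L(\lambda^{\mu-2m})$. Division by the weights of $J$ and $J^\sharp$ leaves $O_L(\lambda^\vartheta)$.

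In the block with $g,h\in\Pi X$ we have $\mu>2m$. So this block of $C_0$ is the norm limit of the compact operators $\Pi^*R_0(\zeta)\Pi$. The other blocks have finite rank. This proves \eqref{free}.

\subsection*{Step 3: imaginary energies}
Let $z=\pm i\lambda^{2m}$, $R_V=(H-z)^{-1}$, $f\in X$ and $u=R_Vf$. We claim that
\begin{equation}\label{ap}
\|u\|_{X^*}\lesssim\|f\|_X+\lambda^{m-w}\|u\|_2 .
\end{equation}
This is trivial if $w=m$. Otherwise put $v=\chi(\lambda|x|)u$. Then $Hv=\chi(\lambda|x|)(f+zu)+[H_0,\chi(\lambda|x|)]u$. By the interior $L^2$ estimate, the last term is $O(\lambda^{2m}\|u\|_2+\lambda^\sigma\|f\|_X)$ in $L^2$. Since $b_0+2m-\frac n2=m+w<\sigma$, it follows that $\|Hv\|_{b_0+2m,2}$ is bounded by the right side of \eqref{ap}. As $\N_{b_0}=\{0\}$, Lemma \ref{fred} bounds $\|v\|_{b_0,2}$, and hence $\|v\|_{X^*}$, in the same way. Finally $\|u-v\|_{X^*}\lesssim\lambda^\sigma\|u\|_2$. This proves \eqref{ap}.

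Self-adjointness gives $\lambda^{2m}\|u\|_2^2\le\|f\|_X\|u\|_{X^*}$. Combining this with \eqref{ap}, we find
\begin{equation}\label{RV}
\|R_V\|_{X\to X^*}\lesssim\lambda^{-2w},\qquad\|R_V\|_{X\to L^2}\lesssim\lambda^{-m-w},\qquad\|R_V\|_{L^2\to L^2}\le\lambda^{-2m}.
\end{equation}
Next, Lemma \ref{tay} and the equivalence of norms on polynomials give
\[
\sum_\alpha\lambda^{|\alpha|}|\gamma_\alpha(g)|\lesssim\|\hat g(\lambda\,\cdot)\|_{L^2(|\xi|\le1)}+\lambda^\nu\|g\|_X\lesssim\lambda^{2m-\frac n2}\|(H_0-z)^{-1}g\|_2+\lambda^\nu\|g\|_X .
\]
Therefore
\begin{equation}\label{Jg}
\|Jg\|_X\lesssim\lambda^m\|(H_0-z)^{-1}g\|_2+\lambda^w\|g\|_X .
\end{equation}
So $J$ factors boundedly through the map $g\mapsto(\lambda^m(H_0-z)^{-1}g,\lambda^wg)$ into $L^2\oplus X$, for either sign of $z$. On the ray $\arg\zeta=\frac\pi{4m}$, the norm of $\cT=JTJ^\sharp$ is thus controlled by that of
\[
\begin{pmatrix}\lambda^{2m}R_0TR_0&\lambda^{m+w}R_0T\\ \lambda^{m+w}TR_0&\lambda^{2w}T\end{pmatrix}
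=\begin{pmatrix}\lambda^{2m}(R_0-R_V)&\lambda^{m+w}R_VV\\ \lambda^{m+w}VR_V&\lambda^{2w}(V-VR_VV)\end{pmatrix},
\]
acting from $L^2\oplus X^*$ to $L^2\oplus X$. By \eqref{RV} and duality, $\cT=O(1)$ on this ray.

\begin{proof}[Proof of Theorem \ref{exp}]
On the ray $\arg\zeta=\frac\pi{4m}$, \eqref{free} gives
\[
I+V\tilde R_0=(I+VR_0)J^{-1}(I-\cT\Gamma)J .
\]
So for small $\lambda$ the operator $I+V\tilde R_0$ is invertible there, and
\[
\tilde\cT:=J(I+V\tilde R_0)^{-1}VJ^\sharp=(I-\cT\Gamma)^{-1}\cT=O(1).
\]
Split the compact operator $VC_0$ into a part of norm less than $\frac12$ and a part of finite rank. Then $I+V\tilde R_0$ is the sum of an invertible holomorphic family and a fixed finite set of rank one operators with coefficients in $\mathfrak P$. Its invertibility is decided by a finite determinant in $\mathfrak P$, which is not identically zero. By Step 1 the determinant does not vanish for small $\lambda$ on any ray. By Cramer's rule, $(I+V\tilde R_0)^{-1}$ and $\tilde\cT$ belong to $\mathfrak R$.

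Now $(*)$ gives $\tilde\cT=r(\log\zeta)+O_\infty(\lambda^{1/4})$ on every ray, with $r$ bounded at infinity. Using \eqref{free} in the other direction, we obtain for small $\lambda$
\begin{equation}\label{inv}
(I+VR_0)^{-1}=J^{-1}(I+\tilde\cT\Gamma)^{-1}J\,(I+V\tilde R_0)^{-1}.
\end{equation}
Hence $\cT=(I+\tilde\cT\Gamma)^{-1}\tilde\cT=\tilde\cT+O_L(\lambda^\vartheta)$. For the $\nu$ of Section \ref{s2} we have $\vartheta=\eps$, and the theorem follows.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exp2}]
Since $\beta>n+4w$, we can choose $\nu>2w$. Put
\[
g=(I+VR_0)^{-1}\bar\eta,\qquad\tilde g=(I+V\tilde R_0)^{-1}\bar\eta\in\mathfrak R .
\]
The kernel of $R_0$ is symmetric, so the complex conjugate of $\widehat{W^*\eta}(\xi)$ is $\hat g(-\xi)$, with $g$ evaluated at $\zeta=|\xi|$.

On the ray $\arg\zeta=\frac\pi{4m}$ we have $g=\bar\eta-VR_V\bar\eta$ and $R_0g=R_V\bar\eta$. So $Jg=O(\lambda^{-w})$ by \eqref{RV} and \eqref{Jg}, and $J\tilde g=O(\lambda^{-w})$ by \eqref{inv}. By $(*)$ and \eqref{inv}, on the real axis
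\[
J\tilde g=O_L(\lambda^{-w}),\qquad J(g-\tilde g)=O_L(\lambda^{\vartheta-w}).
\]
Let $\lambda=\Lambda\tau$ with $\tau\in[\frac13,3]$. By Lemma \ref{tay}, $\chi_*\Theta_\Lambda J^{-1}=O(\Lambda^{m-n/2})$ on $X$. Hence
\[
h_\tau=\chi_*\Theta_\Lambda(g-\tilde g)+\chi_*\rho_\Lambda\tilde g=O(\Lambda^{\nu-2w})\quad\text{in }C^L([\tfrac13,3];X).
\]
For $\frac12\le|\xi|\le2$ and $\tau=|\xi|$ we have
\[
\hat g(\Lambda\xi)=\sum_\alpha\gamma_\alpha(\tilde g)(\Lambda\xi)^\alpha+\hat h_\tau(\xi).
\]
Expand $h_\tau$ in a Fourier integral in $\tau$, as in Section \ref{s6}, and use \eqref{Ua}. This shows that $\psi(|\xi|)\hat h_{|\xi|}(\xi)$ is the Fourier transform of a function with $L^1$ norm $O(\Lambda^{\nu-2w})$.

The remaining sum is a finite combination of spherical harmonics with coefficients in $\mathfrak R$. By hypothesis these coefficients are bounded, so $(*)$ applies with $c=0$. Its remainders $O_\infty(\lambda^{1/4})$ can be absorbed into $\hat e$.
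\end{proof}

\end{document}
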